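# An amenable oligomorphic group with metrizable universal minimal flow that is not uniquely ergodic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an $\aleph_0$-categorical structure whose automorphism group is amenable and has a metrizable universal minimal flow, but is not uniquely ergodic. Thus the unique ergodicity problem of Angel, Kechris, and Lyons has a negative answer even for oligomorphic groups. The universal minimal flow is the space of transversals of an invariant partition into pairs, and its comeager orbit admits continuum-many ergodic invariant measures.

## 1. Introduction

Ackerman, Freer, Kwiatkowska, and Patel [AFKP] proved that the isomorphism class of a countable structure admits exactly one $S_\infty$-invariant probability measure if and only if the structure is highly homogeneous. For an $\aleph_0$-categorical structure in its canonical language, Ramsey's theorem shows that high homogeneity is equivalent to minimality of the orbit closure. So for $S_\infty$, minimality forces uniqueness, as it does in the theorem of Glasner and Weiss [GW].

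In this paper we ask whether this persists when $S_\infty$ is replaced by an *oligomorphic* group, that is, a closed permutation group of a countable set with finitely many orbits on $n$-tuples for each $n$. These are the automorphism groups of the $\aleph_0$-categorical structures.

### 1.1. Motivation and main results

A Polish group is *uniquely ergodic* when each of its minimal flows admits exactly one invariant probability measure. Angel, Kechris, and Lyons [AKL, Question 15.1] asked whether every amenable Polish group with metrizable universal minimal flow is uniquely ergodic. This was confirmed for many oligomorphic groups [GW, AKL, PS]. Jahel and Tsankov [JT] found a general source of such results: in a measure-preserving action of an oligomorphic group, the $\sigma$-fields attached to two algebraically closed sets of imaginaries are conditionally independent over that of their intersection.

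Recently Melleray [M] answered the general question negatively, using the homogeneous dual Ramsey theorem of Hubička, Konečný, Sokić, and Todorčević. He also reports an independent example, not yet published, of Jahel and de Rancourt. Melleray's groups preserve two given measures on a Cantor space. These measures take infinitely many values, and the groups are not oligomorphic. To our knowledge the oligomorphic case has remained open. We settle it.

**Theorem 1.1.** *There is an oligomorphic group $G$, preserving a partition of a countable set into pairs, such that the compact space $\mathcal X$ of transversals of this partition has the following properties.*

1. *$\mathcal X$ is the universal minimal flow of $G$.*
2. *The fair coin-tossing measure on $\mathcal X$ is invariant, and so $G$ is amenable.*
3. *$\mathcal X$ has a comeager orbit, on which continuum-many ergodic invariant measures are concentrated.*
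4. *Some invariant measure gives the comeager orbit measure zero.*

Here is the idea. Certain finite sets of pairs carry labels in a vector space $W$ over $\mathbb F=\mathbb F_2$. Each $\theta\in W^*$ determines a system of linear equations on transversals, including a parity check on each set whose label is not killed by $\theta$. A random solution for a random $\theta$ gives a biased invariant measure. The system for $\theta=0$ is empty, and a Ramsey argument shows that no proper subflow exists.

Most of the work goes into obtaining the Ramsey property together with $\aleph_0$-categoricity. In Section 3 we prove a Ramsey theorem for families of vector spaces indexed by $\theta$, and we produce Ramsey witnesses that are locally tree-like. In Section 4 we insert these witnesses, one at a time, into a predimension construction in the style of Hrushovski. Section 5 contains the proof of Theorem 1.1.

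### 1.2. Additional motivation

Evans, Hubička, and Nešetřil [EHN1] showed that Hrushovski's $\aleph_0$-categorical sparse graphs have no $\aleph_0$-categorical expansion with amenable automorphism group. Our predimension assigns a large rank to each Ramsey witness, however dense the witness is. It gives a construction of this kind whose automorphism group is extremely amenable.

Angel, Kechris, and Lyons also asked about concentration on the generic orbit [AKL, Question 15.3]. Parts (3) and (4) show that concentration can fail, and that requiring it does not restore uniqueness. Our construction uses an infinite language. We do not know whether there is an example that is homogeneous in a finite relational language.

## 2. Preliminaries

### 2.1. Flows and Ramsey classes

A *flow* is a continuous action on a compact Hausdorff space. A group is *amenable* when every flow has an invariant probability measure, and *extremely amenable* when every flow has a fixed point. The ergodic invariant measures on a metrizable flow are the extreme points of the set of invariant measures.

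We write $C\to(B)^A$ when every 2-coloring of the copies of $A$ in $C$ is constant within some copy of $B$. A class is *Ramsey* when it contains such a $C$ for all of its members $A,B$. If a Fraïssé class of finite rigid structures is Ramsey, then the automorphism group of its limit is extremely amenable [KPT]. This holds equally for classes with a distinguished notion of embedding; see [EHN1, §2].

### 2.2. Three combinatorial results

In a language with partial functions, substructures are required to be closed under the functions.

**Theorem 2.1** ([NR], [HN1], [EHN2]). *Consider a hereditary class of finite structures with relations and partial functions that is closed under free amalgamation. Its members, equipped with arbitrary linear orders, form a Ramsey class.*

By iteration, for each ordered member $Q$ there is an ordered member $D$ with the following property. For every 2-coloring of the substructures of $D$, there is a copy of $Q$ in which isomorphic ordered substructures have the same color.

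Call a graph *$N$-chordal* when it has no induced cycle of length between $4$ and $N$.

**Theorem 2.2** (Januszkiewicz–Świątkowski [JŚ, §19]). *For all $m,d,N\ge1$ there is a finite $m$-partite $N$-chordal graph in which every clique lies in an $m$-clique, and every $(m-1)$-clique lies in exactly $d$ of these.*

Indeed, for every $k\ge6$ they construct a $k$-systolic $m$-simplex of finite groups, with trivial group on the whole simplex and prescribed finite groups on its faces of codimension one. Take the latter groups of order $d$, take $k>N$, and pass to the link of a vertex in the development.

**Theorem 2.3** (Bergelson–Leibman [BL]). *Let $\mathcal N$ be a nilpotent group, and fix a linear order on the nonempty subsets of $\mathbb N$ of size at most $d$. Given elements $g_{i,T}\in\mathcal N$ for $i\le k$ and such subsets $T$, let $P_i(S)$ be the ordered product $\prod_{T\subseteq S}g_{i,T}$. For every finite coloring of $\mathcal N$ there are $h\in\mathcal N$ and a nonempty finite $S$ such that $h,hP_1(S),\dots,hP_k(S)$ have the same color.*

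**Corollary 2.4.** *Let $\mathfrak n$ be a nilpotent associative $\mathbb F$-algebra, let $p_1,\dots,p_k\colon\bigoplus_{\mathbb N}\mathbb F\to\mathfrak n$ be linear, and let $\mathcal N$ be the group generated by all $1+p_i(v)$. For every finite coloring of $\mathcal N$ there are $h\in\mathcal N$ and $v\ne0$ such that $h$ and all the $h(1+p_i(v))$ have the same color.*

*Proof.* Fix $p=p_i$, with values $y_1,y_2,\dots$ on the basis. Order the nonempty finite sets by size and then lexicographically. Define $g_T\in\mathcal N$ recursively by
$$1+\sum_{s\in S}y_s=\prod_{\emptyset\ne T\subseteq S}g_T .$$
Then $g_T$ is a universal noncommutative polynomial in $(y_s)_{s\in T}$. By induction, it becomes $1$ when any one of these variables is set to $0$. So each of its nonconstant monomials involves all of the variables, and $g_T=1$ when $|T|$ is large. Now apply Theorem 2.3. ∎

### 2.3. Frames

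Vector spaces are over $\mathbb F$, and are finite unless stated otherwise. A *level* is an element of $\{1,2,\dots\}\cup\{\infty\}$. A filtered space $V=V_{\ge1}\supseteq V_{\ge2}\supseteq\cdots$ has graded pieces $V_{\ge j}/V_{\ge j+1}$, and $\bigcap_jV_{\ge j}$ at level $\infty$.

**Definition 2.5.** A **frame** consists of a vector space $W$, a graded space $E=\bigoplus_jE_j$ with $E_\infty=\mathbb F\mathbf 1$, and for each $\theta\in W^*$ a filtered space $V_\theta$ with an identification $\operatorname{gr}V_\theta=E$.

A **morphism** $f=(a,b,u)$ into a frame $(W',E',(V'_\theta))$ consists of a linear injection $a\colon W\to W'$, a graded injection $b\colon E\to E'$, and for each $\theta\in W'^*$ a filtered map $u(\theta)\colon V_{\theta a}\to V'_\theta$ with $\operatorname{gr}u(\theta)=b$. Composition is given by
$$(a',b',u')(a,b,u)=\bigl(a'a,\ b'b,\ \theta\mapsto u'(\theta)\,u(\theta a')\bigr).$$

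Each $u(\theta)$ is injective. A **subframe** $S$ of a frame is a morphism into it, taken up to isomorphism of the source. It determines subspaces $W(S)$, $E(S)$, and $V_\theta(S)$. We write $S\le S'$ when $S$ factors through $S'$. The least subframe is the *trivial* one, with $W=0$ and $E=\mathbb F\mathbf 1$.

A frame is **standard** when $W$ and each $E_j$ have ordered bases and $V_\theta=E$ for all $\theta$. We identify standard frames having the same dimensions. Every frame is isomorphic to a standard one.

A basis vector is a *pivot* of a subspace when it is the last basis vector occurring in some vector of that subspace. Let $f=(a,b,u)$ be a morphism of standard frames. Its pivots are those of the image of $a$ and, level by level, those of the image of $b$. Let $r_a\colon W'\to W$ and $r_b\colon E'\to E$ delete all other coordinates. Then
$$\hat f=\bigl(r_aa,\ r_bb,\ \tau\mapsto r_b\,u(\tau r_a)\bigr)$$
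is an automorphism of the source. Call $f$ **reduced** when $\hat f=1$; this is a version of reduced echelon form. If $\sigma$ is an automorphism and $g$ is reduced, then
$$\widehat{f\sigma}=\hat f\sigma\qquad\text{and}\qquad\widehat{gf}=\hat f. \tag{1}$$
The second identity holds because the deletion maps of $gf$ are the composites of those of $f$ and $g$. Hence reduced morphisms are closed under composition, and every subframe of a standard frame has a unique reduced representative.

We will use two operations on a standard frame $\mathbf D$.

*Trimming.* Given reduced morphisms into $\mathbf D$, let $E''$ be the span of the images of their maps $b$. Delete the coordinates of $E$ that are not pivots of $E''$. The morphisms remain reduced, and $E''$ maps isomorphically onto the new graded space.

*Marking.* For each subframe $S$ and each $\theta$, fix a filtered map $q_{S,\theta}\colon E\to E/E(S)$ that has kernel $V_\theta(S)$ and whose graded map is the quotient map. Let $\Xi$ be a finite set of *markers*, each having a subframe $S(\xi)$ as its *type*. Form the standard frame $\mathbf D^\Xi$ with the same $W$ and with graded space
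$$E\oplus\bigoplus_{\xi\in\Xi}E/E(S(\xi)),$$
placing the new basis vectors first in each level. For $\Xi'\subseteq\Xi$, define a reduced morphism $g_{\Xi'}\colon\mathbf D\to\mathbf D^\Xi$ by $a=1$ and
$$u(\theta)z=\bigl(z,\ (q_{S(\xi),\theta}\,z)_{\xi\in\Xi'}\bigr),$$
with the other components zero. The morphisms $g_{\Xi'}$ and $g_{\Xi''}$ agree on a subframe $T$ whenever $T\le S(\xi)$ for all $\xi\in\Xi'\mathbin\triangle\Xi''$.

## 3. Two Ramsey theorems

### 3.1. A Ramsey theorem for frames

We make a coloring insensitive to one coordinate at a time, as in the usual proofs of the Hales–Jewett and Graham–Leeb–Rothschild theorems.

List the basis vectors of a standard frame, other than $\mathbf 1$, as follows. First list those of $W$, in order. Then list those of $E$ by decreasing level, and in order within each level.

For a listed vector $e$, let $\pi$ set the $e$-coordinate to zero. Let $\pi_e$ be the triple $(\pi,1,1)$ if $e\in W$, and $(1,\pi,\pi)$ if $e\in E$. We compose such non-injective triples by the same formula as morphisms. If $f$ is reduced and $e$ is not one of its pivots, then $\pi_ef$ is a reduced morphism with the same pivots.

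**Lemma 3.1.** *Let $\mathbf A,\mathbf B$ be standard frames and let $e$ be a listed vector of $\mathbf B$. Obtain $\mathbf B'$ by replacing $e$ with sufficiently many consecutive basis vectors. Then for every 2-coloring $\chi$ of the morphisms $\mathbf A\to\mathbf B'$ there is a reduced $g\colon\mathbf B\to\mathbf B'$ such that*

(a) *$\chi(gf)=\chi(g\pi_ef)$ for every reduced $f\colon\mathbf A\to\mathbf B$ of which $e$ is not a pivot;*

(b) *the linear maps making up $g$ fix every vector listed before $e$.*

*Proof.* Let $U$ be the span of the new vectors. For $v\in U$, let $g_v$ send $e$ to $v$ and fix the other basis vectors, with $u$ constant. Thus $g_v\pi_e=g_0$. Throughout, $\lambda$ denotes a linear combination of the coordinates that follow $e$ in its own space, $W$ or $E_j$. We define a group $\Gamma$ of automorphisms of $\mathbf B$ and, for $\gamma\in\Gamma$, automorphisms $\gamma_v$ of $\mathbf B'$.

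If $e\in W$, let $\Gamma$ consist of all $\gamma=(1+e\lambda,\,1,\,t)$ such that $t(\theta)=1$ whenever $\theta(e)=0$. Put
$$\gamma_v=\bigl(1+v\lambda,\ 1,\ \theta\mapsto t(\theta g_v)\bigr).$$

If $e\in E_j$, let $\Gamma$ consist of all $\gamma=(1,\,1+e\lambda,\,\theta\mapsto1+e(\lambda+\mu_\theta))$, where each $\mu_\theta$ is a combination of coordinates of levels less than $j$. Obtain $\gamma_v$ by replacing $e$ with $v$.

In both cases $\gamma_vg_v=g_v\gamma$ and $\gamma_0=1$.

*Every $f=(a,b,u)$ as in* (a) *equals $\gamma\pi_ef$ for some $\gamma\in\Gamma$.* Since $e$ is not a pivot, the coordinate $e^*$ agrees with some $\lambda$ on the image of $a$, or of $b$.

If $e\in W$, put $\theta'=\theta(1+e\lambda)\pi$. We need $t(\theta)u(\theta')=u(\theta)$. This can be solved, because the filtered automorphisms with graded map $1$ act transitively on the filtered maps with graded map $b$. When $\theta(e)=0$ we have $\theta'=\theta$, and we take $t(\theta)=1$.

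If $e\in E_j$, then $(e^*+\lambda)u(\theta)$ vanishes on levels $\ge j$. As $u(\theta)$ is injective modulo those levels, this functional has the form $\mu_\theta u(\theta)$, as required.

*Corollary 2.4 applies to the maps $v\mapsto\gamma_v-1$.* For this step let $U$ have countably infinite dimension. If $e\in E$, these maps are linear, and the product of any two of their values is zero.

If $e\in W$, consider the maps $\varphi\colon W'^*\to E$ whose component in the $k$-th nonzero level is a polynomial of degree at most $k\dim W$, for each $k$. The group generated by the $\gamma_v$ acts faithfully on this space by
$$(\gamma_v\varphi)(\theta)=t(\theta g_v)\,\varphi(\theta+\theta(v)\lambda).$$
The right side depends on $v$ only through $\theta(v)\in\mathbb F$, and equals $\varphi(\theta)$ when $\theta(v)=0$. Hence $\gamma_v-1$ is linear in $v$. Filter the space first by the least level at which $\varphi$ is nonzero, and then by the degree of that component in the coordinates outside $U$. This filtration is finite, and each $\gamma_v-1$ moves every term into the next. So these operators generate a nilpotent algebra.

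Now color each $h$ in the group generated by the $\gamma_v$ with the tuple $(\chi(hg_0f))_f$, where $f$ ranges as in (a). The number of colors does not depend on $U$. By Corollary 2.4 and compactness, if $\dim U$ is large then there are $h$ and $v\ne0$ such that
$$\chi(hg_v\gamma\pi_ef)=\chi(h\gamma_vg_0f)$$
does not depend on $\gamma\in\Gamma$, for each $f$.

The pivots of $hg_v$ are the basis vectors outside $U$ and the last basis vector occurring in $v$. It follows that $\sigma=\widehat{hg_v}$ lies in $\Gamma$. In the case $e\in W$, we use here that the third component of $h$ equals $1$ at every $\theta$ vanishing on $U$. Then $g=hg_v\sigma^{-1}$ is reduced and satisfies (a) and (b). ∎

**Proposition 3.2.** *For all standard frames $\mathbf A,\mathbf B$ there is a standard frame $\mathbf D$ with the following property. For every 2-coloring $\chi$ of the reduced morphisms $\mathbf A\to\mathbf D$, there is a reduced $g\colon\mathbf B\to\mathbf D$ such that $\chi(gf)$ is the same for all reduced $f\colon\mathbf A\to\mathbf B$.*

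*Proof.* Extend colorings arbitrarily to all morphisms. We show by induction on $s$, for all $\mathbf B$ at once, that for a suitable $\mathbf D$ we can achieve Lemma 3.1(a) for the first $s$ listed vectors simultaneously.

Let $e$ be the $s$-th vector, and form $\mathbf B'$ as in Lemma 3.1. The inductive hypothesis gives $g'\colon\mathbf B'\to\mathbf D$. Lemma 3.1, applied to the coloring $\chi(g'\,\cdot)$, gives $g\colon\mathbf B\to\mathbf B'$. Then $g'g$ works for $e$. Suppose an earlier vector $e'$ is not a pivot of $f$. Then it is not a pivot of $gf$ or of $g\pi_{e'}f$, and $\pi_{e'}g\pi_{e'}=\pi_{e'}g$ by (b). Therefore
$$\chi(g'gf)=\chi(g'\pi_{e'}gf)=\chi(g'\pi_{e'}g\pi_{e'}f)=\chi(g'g\pi_{e'}f).$$
This completes the induction.

Applying $\pi_e$ for every non-pivot $e$ turns a reduced $f$ into the coordinate inclusion onto its pivots, with $u$ constant. So we can make the color depend only on the set of pivots. Do this for a frame sufficiently larger than $\mathbf B$, and finish with the product form of Ramsey's theorem. ∎

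### 3.2. Locally tree-like witnesses

The next two results belong to the circle of the girth Ramsey theorem of Reiher and Rödl [RR]. The device of gluing copies and then making a selection in each copy is taken from Hubička and Nešetřil [HN2, §§3–4], who use it for edge colorings. We combine it with Theorem 2.2 in order to color sets of all sizes.

**Lemma 3.3.** *Let $\Delta$ be a finite simplicial complex and let $N\ge1$. There is a finite $N$-chordal graph with a "type" map to the vertices of $\Delta$ such that*

(a) *every clique is mapped bijectively onto a face;*

(b) *for every 2-coloring $\chi$ of the cliques there is a 2-coloring $\chi_0$ of the faces such that every face is the type of a clique $\sigma$ with $\chi(\tau)=\chi_0(\operatorname{type}\tau)$ for all $\tau\subseteq\sigma$.*

*Proof.* The typed graphs satisfying (a) form a free amalgamation class. Apply Theorem 2.1 to the disjoint union of the faces, each ordered by type. This gives a graph satisfying (a) and (b), and it suffices to prove the lemma for its clique complex. So we may assume that $\Delta$ is the clique complex of a graph.

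Start with the complete graph on the vertices of $\Delta$, which is $N$-chordal and satisfies (b). For each non-edge $\{x,y\}$ of $\Delta$ in turn, we replace the current graph $\Lambda$ by a new one. The new graph maps homomorphically to $\Lambda$, retains these two properties, and has no edge of type $\{x,y\}$. At the end, (a) will hold.

Let $\tau_1,\dots,\tau_m$ be the cliques of $\Lambda$ having no vertex of type $x$ or $y$. Take an $m$-partite $mN$-chordal graph from Theorem 2.2, with $d=m2^{m+2}$. Call its $m$-cliques $c=(c_1,\dots,c_m)$ *chambers*. For $v\in\Lambda$, put
$$[c,v]=\bigl(v,\ \{c_j: v\notin\tau_j\}\bigr),$$
and call the second entry the *support*. Let $\Lambda'$ be the union of the resulting copies $[c,\Lambda]$ of $\Lambda$. Each copy is an induced subgraph, since projection to $\Lambda$ is a homomorphism.

We check that $\Lambda'$ is $N$-chordal. Given an induced cycle of length between $4$ and $N$, choose a chamber for each of its edges. These chambers induce a chordal graph, whose maximal cliques form a clique tree. Assign to each maximal clique the vertices of the cycle whose supports it contains. This is a tree decomposition of the cycle, and each bag lies in one copy $[c,\Lambda]$. The intersection of two distinct maximal cliques misses some part $j$. So the intersection of their bags lies in some $[c,\tau_j]$, and is a clique. An induced cycle is not separated by a clique, so the cycle lies in a single bag. This contradicts the $N$-chordality of $\Lambda$.

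A vertex of type $x$ or $y$ lies in only one copy. Independently in each copy, delete either all vertices of type $x$ or all vertices of type $y$, with equal probabilities. The remaining induced subgraph is $N$-chordal and has no edge of type $\{x,y\}$.

Let $n\ge d$ be the number of chambers. The clique $[c,\tau_j]$ depends only on $c\setminus\{c_j\}$, so there are at most $mn/d$ such cliques. For each coloring of these, at least $n/2^m$ chambers show a common pattern on $\tau_1,\dots,\tau_m$. The probability that all of those chambers make the same deletion is at most $2^{1-n/2^m}$. Since
$$2^{mn/d}\cdot2^{1-n/2^m}<1,$$
we can fix the deletions so that, under every coloring, two chambers making different deletions show the same pattern.

The colorings of those two copies combine into a coloring of the cliques of $\Lambda$ that omit type $x$ or omit type $y$. These include all cliques whose type is a face. Extend the coloring arbitrarily. Then (b) for $\Lambda$ gives (b) for the new graph. ∎

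**Proposition 3.4.** *Let $\mathcal Q$ be a finite set of finite ordered structures with relations and partial functions of positive arity, and let $N\ge1$. There is a finite set $Z$ covered by finitely many **cells**, each a subset identified with a member of $\mathcal Q$, such that*

(i) *any two cells meet in a common substructure;*

(ii) *any $N$ cells occur in a sequence of cells in which every term after the first meets the union of the earlier terms inside a single earlier term;*

(iii) *for every 2-coloring of the subsets of $Z$, one can choose a cell for each member of $\mathcal Q$ so that isomorphic substructures of the chosen cells have the same color.*

*Proof.* Apply Theorem 2.1 to the disjoint union of the members of $\mathcal Q$, obtaining $D$. Call the copies in $D$ of members of $\mathcal Q$ *targets*. Let $\Omega$ be the set of substructures of $D$, and for $S\subseteq D$ let
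$$S^+=\{U\in\Omega: S\not\subseteq U\}.$$
If $S$ is a substructure, then $x\in S$ if and only if $\{x\}^+\subseteq S^+$. Apply Lemma 3.3, with $N|\Omega|$ in place of $N$, to the complex generated by the sets $T^+$ for targets $T$.

For each target $T$ and each clique $\sigma$ whose type is contained in $T^+$, add new vertices to $\sigma$ to obtain a set $\bar\sigma$ having exactly one vertex of each type in $T^+$. These new vertices are used only for this pair $(T,\sigma)$. The corresponding cell is
$$\bigl\{\bigl(x,\ \bar\sigma|_{\{x\}^+}\bigr): x\in T\bigr\}.$$

Two cells share exactly those $x$ that belong to every $U\in\Omega$ not occurring as a type in $\bar\sigma\cap\bar\sigma'$. These form a substructure, which proves (i).

The cliques of $N$ given cells induce a chordal graph. List its maximal cliques so that each meets the union of the earlier ones inside one of them. Take a cell for each, and then append those of the given cells not yet listed. The sets $\bar\sigma$ then have the property in (ii). So do the cells, since a point $(x,\tau)\in Z$ belongs to a cell exactly when $\tau\subseteq\bar\sigma$.

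For (iii), let $S$ be a substructure of a target. Give each clique $\tau$ of type $S^+$ the color of $\{(x,\tau|_{\{x\}^+}):x\in S\}$, and color the other cliques arbitrarily. Lemma 3.3(b) yields a coloring of the substructures of targets that is reproduced, for each target, on some cell. Now use the choice of $D$. ∎

## 4. An $\aleph_0$-categorical Ramsey class

### 4.1. Configurations

A **configuration** is a finite set of *points* together with a family of nonempty subsets called *blocks*, each having a type in $\{0,1,2,\dots\}$. The blocks of type $0$ are the singletons. Any subset is again a configuration, with the blocks that it contains. A **framed** configuration has in addition a frame, and a subframe $\mathbf V(D)$ for each block $D$, monotone in $D$. We let $\mathbf V(\emptyset)$ be trivial, and we write $W(D)$, $E(D)$, $V_\theta(D)$ for the associated spaces. For a subset $Y$, let $E[Y]$ be the colimit of the spaces $E(D)$, where $D\subseteq Y$ is a block or is empty.

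We will recursively construct framed configurations $C_0,C_1,\dots$. In $C_k$, the whole set is a block of type $k$ whose subframe is the whole frame, and all other blocks have smaller type. *In every configuration, framed or not, each block of type $k$ is required to be isomorphic to $C_k$ in the corresponding sense.* Here arbitrary isomorphisms of frames are allowed. The configuration $C_0$ is a point, with $W=0$ and $E=E_1\oplus\mathbb F\mathbf 1$, where $\dim E_1=1$.

We will also choose integers $1=K_0<K_1<\cdots$. The **predimension** of a configuration $Y$ is
$$\delta(Y)=\sum_{\text{blocks }D\subseteq Y}\omega_D,$$
where the weight $\omega_k$ of blocks of type $k$ is determined by $\delta(C_k)=K_k$. A subscript $D$ always stands for the type of $D$.

Put $F_0(t)=2^t-1$ and $L_0=n_0=0$. For $k\ge1$ put
$$L_k=F_{k-1}(3K_k),\qquad R_k=3K_k+3L_k+2^{L_k}\max_{l<k}|\omega_l|,\qquad n_k=F_{k-1}(R_k).$$
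These numbers are known before $C_k$ is built, and we will have $|C_k|>n_k$. Afterwards we set $F_k(t)=F_{k-1}(t)$ for $t<K_k$, and $F_k(t)=|C_k|\,F_{k-1}(t)$ for $t\ge K_k$. Thus $F_k(t+1)\ge2F_k(t)$, and $F(t)=\lim_kF_k(t)$ is finite.

**Definition 4.1.** A subset $Y$ of a configuration $M$ is **tame** when $|Y\cap D|\le n_D$ for every block $D\not\subseteq Y$. It is **tight** when the same holds with $L_D$ in place of $n_D$. It is **closed**, written $Y\le M$, when it is tame and $\delta(Z)>\delta(Y)$ for every tame $Z\supsetneq Y$.

Tight sets are tame, and a tame subset of a tame set is tame. Intersections of tame sets are tame, so tame sets $X,Y$ have a least tame superset $X\vee Y$.

**Definition 4.2.** The class $\mathcal C_i$ consists of the configurations, with blocks of types at most $i$, in which

- (C1) every tame set $Y$ satisfies $\delta(Y)\ge0$ and $|Y|\le F_i(\delta(Y))$;
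- (C2) every block is closed;
- (C3) every nonempty family of maximal blocks of a tame set has a member $D$ with at most $L_D$ points in the union of the other members.

Tame subsets of members of $\mathcal C_i$ belong to $\mathcal C_i$, and the empty set is always closed. For tame $X,Y$ write
$$\delta(X,Y)=\delta(X)+\delta(Y)-\delta(X\cap Y).$$
This is the total weight of the blocks lying in $X$ or in $Y$.

For $k\ge1$, the configuration $C_k$ will belong to $\mathcal C_k$ and satisfy the following.

- (H1) Every tame $Y\subsetneq C_k$ belongs to $\mathcal C_{k-1}$.
- (H2) Suppose $X,Y\subsetneq C_k$ are tame, $O\subseteq C_k$, and $\delta(X,Y)+|O|\le R_k$. Then $X\cup Y\cup O$ is contained in a tame $P\subsetneq C_k$ for which $E[P]\to E(C_k)$ is injective.
- (H3) $V_0(C_k)$ is the direct sum of the spaces $V_0(p)$, for $p\in C_k$, amalgamated over $\mathbb F\mathbf 1$.

### 4.2. Closure and amalgamation

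In this subsection we assume that $C_1,\dots,C_i$ have been built, and that $M\in\mathcal C_i$.

We first describe an operation. Let $Z$ be a tame set containing tame sets $X$ and $Y$. Let $\mathcal D$ be the family of maximal blocks of $Z$ that lie in neither $X$ nor $Y$. For $D\in\mathcal D$, let $O_D$ be the set of points of $D$ lying in other members of $\mathcal D$. Suppose that $P\subsetneq D$ is tame in $D$ and contains $O_D$ and $D\cap(X\cup Y)$. *Peeling* $D$ produces
$$Z'=(Z\setminus D)\cup P\ \supseteq X\cup Y.$$
Every block of $Z$ lies in $Z'$ or in $D$, and so $Z'$ is tame.

**Lemma 4.3.** *Let $X,Y\subseteq M$ be tame, and let $\mathcal D$ be as above for $Z=X\vee Y$. Then*
$$\delta(X\vee Y)+\sum_{D\in\mathcal D}2K_D\le\delta(X,Y).$$

*Proof.* By minimality of $Z$, no member of $\mathcal D$ can be peeled. So $\mathcal D$ contains no singleton, and (H2) gives
$$t_D:=\delta(X\cap D,\,Y\cap D)>R_D-|O_D|\qquad(D\in\mathcal D).$$
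By (C3), we can order $\mathcal D$ so that each $D$ has at most $L_D$ points in earlier members. It follows that $\sum|O_D|\le2\sum L_D$.

Assign each block of $Z$ that lies in neither $X$ nor $Y$ to the first member of $\mathcal D$ containing it. If $D$ has type $k$, then at most $2^{L_k}$ of its blocks lie in earlier members. So the weight assigned to $D$ is at most
$$K_k-t_D+2^{L_k}\max_{l<k}|\omega_l|\ \le\ |O_D|-2K_k-3L_k.$$
Summing over $\mathcal D$ gives the result. ∎

In particular, $\delta$ is submodular on the lattice of tame sets.

**Corollary 4.4.**

(a) *If $A\le M$ and $Y$ is tame, then $A\cap Y\le Y$.*

(b) *The relation $\le$ is transitive, and intersections of closed sets are closed.*

(c) *For tame $X,Y$ and any $O\subseteq M$, there is a closed set containing $X\cup Y\cup O$ whose predimension is at most $\delta(X,Y)+|O|$.*

(d) *Closed sets are tight.*

*Proof.* If $Z$ is tame and $A\cap Y\subsetneq Z\subseteq Y$, then $\delta(Z)-\delta(A\cap Y)\ge\delta(A\vee Z)-\delta(A)>0$. This proves (a). If $A\le B\le M$ and $Z\supsetneq A$ is tame, then $\delta(Z)\ge\delta(Z\cap B)\ge\delta(A)$, with at least one inequality strict. Together with (a), this proves (b).

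For (c), singletons are tame, so Lemma 4.3 gives a tame superset satisfying the bound. Among the tame supersets of least predimension, a maximal one is closed. For (d), if a block $D$ is not contained in $A\le M$, then $\delta(A\cap D)<K_D$ by (a). Hence $|A\cap D|\le L_D$ by (H1). ∎

**Lemma 4.5.** *Let $A\le M$, and let $\mathcal A$ be a nonempty family of maximal blocks of $M$, none contained in $A$. Then some $D\in\mathcal A$ has at most $L_D$ points that lie in $A$ or in other members of $\mathcal A$.*

*Proof.* Suppose not. For tame $Y$ let
$$\delta'(Y)=\delta(Y)+\sum_{D\in\mathcal A,\ D\subseteq Y}2K_D .$$
By Lemma 4.3, $\delta'$ is still submodular. Hence
$$d(S)=\min\{\delta'(Y)-\delta(A): Y\supseteq A\cup S\text{ is tame}\}$$
is a monotone submodular function on subsets of $M$. It satisfies $d(\emptyset)=0$, and $d(D)\le3K_D$ for $D\in\mathcal A$. Let $S$ be the set of points lying in at least two members of $\mathcal A$. Shearer's inequality for submodular functions gives
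$$2d(S)\le\sum_{D\in\mathcal A}d(D)\le\sum_{D\in\mathcal A}3K_D .$$

Let $Y$ attain the minimum defining $d(S)$, and let $D\in\mathcal A$. Then $|Y\cap D|>L_D$. If $D\not\subseteq Y$, then (H1) gives $\delta(Y\cap D)>3K_D=\delta'(D)$. So $\delta'(Y\vee D)<\delta'(Y)$, which is impossible. Thus $Y$ contains every member of $\mathcal A$. As $A$ is closed, $d(S)\ge\sum2K_D$, a contradiction. ∎

The *free amalgam* of configurations $B_1,B_2$ over $A=B_1\cap B_2$ is their union, with no new blocks.

**Proposition 4.6.** *If $B_1,B_2\in\mathcal C_i$ and $A$ is closed in both, then their free amalgam belongs to $\mathcal C_i$, and $B_1,B_2$ are closed in it.*

*Proof.* A subset $Y$ is tame exactly when $Y_1=Y\cap B_1$ and $Y_2=Y\cap B_2$ are tame in $B_1$ and $B_2$. In that case $Y_0=Y\cap A$ is closed in $Y_1$ and in $Y_2$, and
$$\delta(Y)=\delta(Y_1)+\delta(Y_2)-\delta(Y_0).$$
So $\delta(Y)>\delta(Y_s)$ unless $Y=Y_s$, for $s=1,2$. It follows that closed subsets of $B_s$ are closed in the amalgam, which gives (C2) and the last assertion. If $Y$ equals neither $Y_1$ nor $Y_2$, then $|Y|\le2F_i(\delta(Y)-1)\le F_i(\delta(Y))$, which gives (C1).

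For (C3), consider a family of maximal blocks of $Y$. If all of them lie in $Y_1$, use (C3) there. Otherwise apply Lemma 4.5, for $Y_0\le Y_2$, to those that do not lie in $Y_1$. ∎

**Lemma 4.7.** *Suppose that $M$ is framed and that $X,Y\subseteq M$ are tight. Then the pushout of $E[X]$ and $E[Y]$ over $E[X\cap Y]$ maps injectively into $E[M]$. In particular, $E[X]\to E[M]$ is injective.*

*Proof.* Start with $Z=M$. While $\mathcal D$ is nonempty, use (C3) to choose $D\in\mathcal D$ with $|O_D|\le L_D$. The set $O_D\cup(D\cap X)\cup(D\cap Y)$ has at most $3L_D$ points. By (H2), we can peel $D$ using a set $P$ for which $E[P]\to E(D)$ is injective. (For a singleton $D$, take $P=\emptyset$.) The space $E[Z]$ is the pushout of $E[Z']$ and $E(D)$ over $E[P]$, and so $E[Z']\to E[Z]$ is injective. When $\mathcal D$ becomes empty, $E[Z]$ is the pushout in the statement. ∎

**Definition 4.8.** The class $\mathcal K_i$ consists of the framed members $M$ of $\mathcal C_i$ whose frame $\mathbf V(M)$ is standard, has $W=\sum_DW(D)$, and makes $E[M]\to E$ bijective.

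Let $Y\le M\in\mathcal K_i$. We define a subframe $\mathbf V(Y)$. Take $W(Y)=\sum_{D\subseteq Y}W(D)$ and the graded space $E[Y]$. For $\tau\in W(Y)^*$, let $V_\tau$ be the colimit of the corresponding spaces of the blocks of $Y$, filtered by the images of their filtrations. The natural map $E[Y]\to\operatorname{gr}V_\tau$ is onto, and its composite into $E$ is injective by Lemma 4.7. So it is an isomorphism, and we do obtain a subframe. Using its reduced representative, we regard $Y$ as a member of $\mathcal K_i$. Lemma 4.7 also gives
$$E(X)\cap E(Y)=E(X\cap Y)\qquad\text{for }X,Y\le M. \tag{2}$$

An **embedding** $A\to B$ in $\mathcal K_i$ is an isomorphism of the configuration $A$ with a closed subset of $B$, together with a reduced morphism $\mathbf V(A)\to\mathbf V(B)$ matching the subframes of corresponding blocks. By (2), distinct points have distinct subframes, so the members of $\mathcal K_i$ are rigid. Taking colimits shows that they all satisfy the conclusion of (H3).

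### 4.3. Adding a block

Suppose that $C_0,\dots,C_{k-1}$ and $K_k$ have been chosen. Put $N_k=2^{n_k+1}+R_k+n_k+2$.

**Lemma 4.9.** *Let $B\in\mathcal C_{k-1}$ satisfy $\delta(B)<K_k$. Let $C$ be a framed configuration with more than $n_k$ points and with blocks of types less than $k$. Suppose $C$ is covered by subconfigurations isomorphic to $B$, called cells, such that every block lies in a cell.*

*Suppose further that any $N_k$ cells belong to a **chart**. This means a family of cells whose union $Q$, equipped with the blocks of these cells only, belongs to $\mathcal C_{k-1}$, has these cells as closed subsets, and has $E[Q]\to E$ injective.*

*Then declaring the whole set to be a block of type $k$ yields a configuration $C_k\in\mathcal C_k$ that satisfies* (H1) *and* (H2)*, and in which every cell is closed.*

*Proof.* A tame $Y\subsetneq C_k$ has at most $n_k$ points. So some chart contains all of its blocks, and $Y$ is tame in that chart. This proves (H1).

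Let $X,Y,O$ be as in (H2). Lemma 4.3 in a chart shows that $\delta(X,Y)\ge0$, and so $|O|\le R_k$. Starting from $X\cup Y\cup O$, repeatedly add a block $D\ne C_k$ that is not contained in the current set but meets it in more than $L_D$ points.

After at most $n_k+1$ steps, there is a chart containing the blocks of $X$ and $Y$, the points of $O$, and the added blocks. In this chart, Corollary 4.4(c) gives a closed superset of $X\cup Y\cup O$ with at most $F_{k-1}(R_k)=n_k$ points. Being tight, it contains all the added blocks. Hence the process stops, at a tame set $P$ with $|P|\le n_k$. The set $P$ is tight in a chart containing all of its blocks, so $E[P]\to E$ is injective by Lemma 4.7. This proves (H2).

Let $A$ be a closed subset of a cell. Then $\delta(A)<K_k$ and $|A|\le n_k$. A chart containing this cell and any given block shows that $A$ is tame in $C_k$. A chart containing this cell and the blocks of a given tame proper subset shows that $A$ is closed in $C_k$. This gives (C2) and the last assertion. Finally, (C1) and (C3) hold for proper tame subsets by (H1), and are immediate for $C_k$ itself. ∎

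**The block $C_1$.** Let $K_1=2$, and take $m=N_1+1$ points. Let $W=\mathbb F$. Let $E_1$ be spanned by $\bar e_1,\dots,\bar e_m$ subject only to $\sum\bar e_l=0$, and let $E_2=\mathbb F\varepsilon$. The subframe of the $l$-th point sends the level-one basis vector of $C_0$ to
$$e_l(\theta)=\begin{cases}\bar e_1+\varepsilon&\text{if }l=1\text{ and }\theta=0,\\ \bar e_l&\text{otherwise.}\end{cases}$$
Any $m-1$ of the $\bar e_l$ are linearly independent, so Lemma 4.9 applies with the points as cells. Moreover,
$$\sum_le_l(0)=\varepsilon\qquad\text{and}\qquad\sum_le_l(1)=0. \tag{3}$$
The first equation gives (H3). The second will produce the biased measure.

**Proposition 4.10.** *Let $k\ge2$, and let $A,B\in\mathcal K_{k-1}$ with $B$ nonempty. We can choose $K_k$ and $C_k\in\mathcal K_k$, satisfying* (H1)–(H3)*, so that $C_k\to(B)^A$.*

*Proof.* Choose $K_k>\max(K_{k-1},\delta(B))$. Apply Proposition 3.2 to $\mathbf V(A)$ and $\mathbf V(B)$, obtaining $\mathbf D$. Let $I$ be the finite set of subframes of $\mathbf D$.

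*Step 1: auxiliary structures.* Let $f\colon\mathbf V(B)\to\mathbf D$ be reduced. Call a subset $Y\sqcup J$ of $B\sqcup I$ *good* when $Y\le B$ and
$$f\mathbf V(Y)\le S\ \text{ for all }S\in I\setminus J,\qquad E(f\mathbf V(B))\cap\bigcap_{S\in I\setminus J}E(S)=E(f\mathbf V(Y)). \tag{4}$$
The whole set and the empty set are good. By (2), intersections of good sets are good.

We make $B\sqcup I$ into an ordered structure $Q_f$. Label a point $p$ by $(0,f\mathbf V(p))$, and an element $S\in I$ by $(1,S)$. These labels are distinct. Name each label by a unary predicate, and order the elements by a fixed order of all possible labels. For each block $D$ of $B$, add a relation on its increasing enumeration that records its type and the subframe $f\mathbf V(D)$. Finally, for each label and each arity up to $|B|+|I|$, add the partial function sending a tuple to the element with that label in the least good set containing the tuple.

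The substructures of $Q_f$ are exactly the good sets. If $A'\le B$ is a copy of $A$ and $S=f\mathbf V(A')$, then $A'\sqcup(I\setminus\{S\})$ is good. Its isomorphism type depends only on $S$. Indeed, $S$ determines the reduced morphism $\mathbf V(A)\to\mathbf D$, and for subsets omitting $S$ the intersection in (4) takes place inside $E(S)$.

*Step 2: the configuration.* Apply Proposition 3.4 to the structures $Q_f$, with $N=N_k$. By taking disjoint copies, we may assume that $Z$ has more than $n_k$ points. Write $Z=C\sqcup\Xi$, where $C$ consists of the points, and an element of $\Xi$ with label $(1,S)$ is a marker of type $S$. The blocks of $C$ are those of the cells.

A cell $c$ modeled on $Q_f$ gives a reduced morphism
$$f_c=g_{c\cap\Xi}\,f\colon\mathbf V(B)\to\mathbf D^\Xi .$$
Two cells meet in a set that is good in both. By the first part of (4), they assign the same subframe of $\mathbf D^\Xi$ to every common block. So $C$ is a framed configuration.

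We claim that every sequence as in Proposition 3.4(ii) is a chart. Each cell $c$ in it meets the union of the earlier cells in a set $Y\sqcup J$ that is good both in $c$ and in one earlier cell. So its points are attached by free amalgamation over the closed set $Y$, and Proposition 4.6 applies. The colimit of the graded spaces changes by a pushout with $E(B)$ over $E(Y)$.

Suppose that the image of $z\in E(B)$ under $f_c$ lies in the span of the earlier cells. Then its components vanish at the markers of $c$ outside $J$, since these markers are new. By the second part of (4), $z\in E(Y)$. So the colimit continues to map injectively, which proves the claim.

*Step 3: the frame.* Trim $\mathbf D^\Xi$, so that its graded space $E$ is spanned by the graded spaces of the cells. Let $V$ be the direct sum of the spaces $V_0(p)$, for $p\in C$, amalgamated over $\mathbb F\mathbf 1$. It contains the space $V_0$ of each cell, so the natural map $V\to E$ is onto. Choose a linear projection $\kappa$ of $V$ onto the kernel of this map, with $\kappa\mathbf 1=0$.

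Add the kernel to $E$ as a new finite level, greater than all finite levels in use. In each $f_c$, replace $u(0)$ by $u(0)+\kappa$. The morphisms remain reduced, agree on common blocks, and have the same graded maps. Now $V$ maps isomorphically onto $V_0$, which is (H3). By Lemma 4.9 we obtain $C_k\in\mathcal K_k$ satisfying (H1) and (H2), in which every cell gives a copy of $B$.

*Step 4: the Ramsey property.* Color the copies of $A$ in $C_k$. Give each subset of $Z$ the color of its set of points when that set is a copy of $A$, and an arbitrary color otherwise. By Proposition 3.4(iii) and Step 1, there are cells $c_f$ such that the color of a copy $A'$ in $c_f$ depends only on the subframe $f\mathbf V(A')$. Extend this to a coloring of all reduced morphisms $\mathbf V(A)\to\mathbf D$. By the choice of $\mathbf D$, some $c_f$ gives a monochromatic copy of $B$. ∎

## 5. The number of ergodic invariant measures

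Iterate Proposition 4.10 so that every pair $A,B$ in $\mathcal K=\bigcup_i\mathcal K_i$, with $B$ nonempty, is eventually treated. Then $\mathcal K$ is a Ramsey class.

It has joint embedding: take the disjoint union, with the direct sum of the frames amalgamated over $\mathbf 1$. Amalgamation follows by the standard argument of Nešetřil. Given embeddings of $A$ into $B_1$ and $B_2$, take $C\to(B_1\sqcup B_2)^A$, and color each copy of $A$ by whether it extends to a copy of $B_1$ along the given embedding. In a monochromatic copy of $B_1\sqcup B_2$, every copy of $A$ extends.

Let $\mathbb M$ be the Fraïssé limit of $\mathcal K$, and let $H$ be its automorphism group. Then $H$ is extremely amenable.

### 5.1. The group and its universal minimal flow

The frame of a point has just one filtered space, and this contains two vectors outside $\mathbb F\mathbf 1$. We call them the *signed points* over that point. The signed points of $B\in\mathcal K$ map into $V_\theta(B)$ for every $\theta$. A *sign function* is an $\mathbb F$-valued function on signed points that takes both values on each pair. Let $\mathcal X$ be the space of sign functions on $\mathbb M$. This is the space of transversals of the pairs.

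Each $B\in\mathcal K$ has a *canonical* sign function, given by the $\mathbf 1$-coordinate on $V_0(B)=E$. Embeddings preserve it, so we obtain a point $x_0\in\mathcal X$. We define $G$ by forgetting $x_0$ and nothing else.

A *sign change* of a standard frame is an automorphism $(1,1,u)$ with $u(\theta)=1$ for $\theta\ne0$ and $u(0)z=z+\lambda(z)\mathbf 1$, where $\lambda$ is linear and $\lambda(\mathbf 1)=0$. A **weak embedding** is defined like an embedding, except that its morphism $f$ need only have $\hat f$ equal to a sign change. If $\sigma$ is a sign change and $f$ is reduced, then $\widehat{\sigma f}$ is a sign change, because $\tau r_a=0$ only when $\tau=0$. Together with (1), this shows that weak embeddings are closed under composition. By (H3), we have the following.

- Every sign function on $B$ becomes the canonical one under a weak isomorphism of $B$ with a member of $\mathcal K$.
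- A weak embedding is an embedding if and only if it preserves the canonical sign functions.
- A weak embedding is determined by its action on signed points.

Let $G$ be the closed group of those permutations of the signed points of $\mathbb M$ that restrict, on each finite closed set, to a weak isomorphism onto a closed set. The stabilizer of $x_0$ in $G$ is $H$.

Call $x\in\mathcal X$ *generic* when it has the following extension property. For every finite closed $A\subseteq\mathbb M$, every weak embedding $A\to B$, and every sign function $y$ on $B$ extending $x|_A$, some weak embedding $B\to\mathbb M$ over $A$ pulls $x$ back to $y$.

By the first two facts above, $x_0$ is generic. Back-and-forth arguments then show that every weak isomorphism between finite closed sets extends to an element of $G$. They also show that two generic functions agreeing on a finite closed set $A$ are conjugate under the pointwise stabilizer of the signed points of $A$. Thus $Gx_0$ is the set of generic functions, and it is a dense $G_\delta$ subset of $\mathcal X$.

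**Proposition 5.1.** *The group $G$ is oligomorphic, and $\mathcal X$ is its universal minimal flow.*

*Proof.* By Corollary 4.4(c), any $n$ points lie in a closed set of size at most $F(n)$. Only finitely many types of block fit into such a set, and its frame is spanned by the frames of its blocks. So there are only finitely many such closed sets up to isomorphism. Hence $H$ and $G$ are oligomorphic.

The rest is the usual argument for precompact expansions [KPT, NVT]. Every subflow of $\mathcal X$ contains an $H$-fixed point. Since $H$ is transitive on points, its only fixed points in $\mathcal X$ are $x_0$ and $x_0+1$. Both have dense $G$-orbits, as the map $x\mapsto x+1$ commutes with $G$. So $\mathcal X$ is minimal.

Any $G$-flow contains an $H$-fixed point $y$. The map $gx_0\mapsto gy$ is uniformly continuous, by the conjugacy statement above. It therefore extends to a continuous equivariant map on $\mathcal X$. ∎

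### 5.2. Continuum-many ergodic invariant measures

Fix a copy of $C_1$ in $\mathbb M$, with signed points $e_1,\dots,e_m$ as in (3). For a measure $\nu$ on $\mathcal X$, let
$$\beta(\nu)=\int(-1)^{x(e_1)+\cdots+x(e_m)}\,d\nu(x).$$

**Proposition 5.2.** *There is a $G$-invariant probability measure $\mu$ on $\mathcal X$ with $\beta(\mu)=1/2$.*

*Proof.* For $B\in\mathcal K$, choose $\theta\in W(B)^*$ uniformly. Then choose uniformly a linear functional $\ell$ on $V_\theta(B)$ with $\ell(\mathbf 1)=1$. Every morphism of frames pulls this distribution of $(\theta,\ell)$ back to the corresponding distribution on its source, because $a$ and all the $u(\theta)$ are injective.

Restricting $\ell$ to the signed points gives a random sign function. These are consistent under weak embeddings, so they define a $G$-invariant measure $\mu$. On $C_1$, equation (3) shows that $\sum x(e_l)$ is uniformly distributed when $\theta=0$, and is zero when $\theta=1$. ∎

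The fair coin-tossing measure has $\beta=0$, so $G$ is not uniquely ergodic. One more lemma will let us locate measures relative to the comeager orbit.

**Lemma 5.3.** *Let $A\le B\in\mathcal K$ and $n\ge1$. There are $n$ embeddings of $B$ into a member of $\mathcal K$ that agree on $A$ and on $W(B)$, and whose images are pairwise disjoint outside $A$.*

*Proof.* Take the free amalgam of $n$ copies of $B$ over $A$. Take $n$ markers $\xi_1,\dots,\xi_n$ of type $\mathbf V(A)$, and frame the $s$-th copy by $g_{\{\xi_s\}}$. The sum of the $n$ copies of $E(B)$, amalgamated over $E(A)$, maps injectively. After trimming it maps bijectively. ∎

We can now prove the main theorem.

*Proof of Theorem 1.1.* Part (1) is Proposition 5.1. The coin-tossing measure is invariant under every permutation preserving the pairs. It pushes forward to every $G$-flow, which gives (2).

For (3), choose an extreme invariant measure $\nu$ that maximizes $\beta$. Then $\nu$ is ergodic, and $\beta(\nu)\ge1/2$ by Proposition 5.2. For $0<t<1/2$, let $\nu_t$ be obtained from $\nu$ by reversing the sign at each point independently with probability $t$. The noise is a Bernoulli shift over an infinite transitive $G$-set, so its product with $\nu$ is ergodic. Hence $\nu_t$ is ergodic. The measures $\nu_t$ are distinct, since
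$$\beta(\nu_t)=(1-2t)^m\beta(\nu).$$

Fix one of the countably many triples $(A,B,y)$ in the definition of genericity. After a sign change on $B$, we may assume that $A\to B$ is an embedding. By Lemma 5.3, for every $n$ there are $n$ copies of $B$ over $A$ in $\mathbb M$ that are pairwise disjoint outside $A$. The $\nu_t$-probability that none of them shows the pattern $y$ outside $A$ is at most $(1-t^{|B|})^n$. Letting $n\to\infty$, we see that $\nu_t$-almost every sign function is generic. This proves (3).

For (4), use Lemma 5.3 to form $B$ from two disjoint copies of $C_1$ with the same space $W$. Identify the first with our fixed copy $A\subseteq\mathbb M$. In the construction of $\mu$, the functional $\theta$ is nonzero on $W(A)$ with probability $1/2$. On this event, by (3), every weak embedding of $B$ over $A$ gives the second block even parity. So the sign function is not generic. Hence $\mu(Gx_0)\le1/2$, and conditioning $\mu$ on the complement of $Gx_0$ proves (4). ∎
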